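\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[a4paper,hmargin=2cm,tmargin=3cm,bmargin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,cite,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\def\d{{\rm d}}
\def\CP{\mathbb{CP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Wy}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Toric gravitational instantons with negative cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a non-perturbative existence theory for toric Poincar\'e-Einstein 4-manifolds, with no self-duality or Hermitian assumption. We prove that the Chen-Teo manifold $\CP^2\setminus S^1$, and infinitely many of the Li-Sun manifolds, carry smooth Einstein metrics with negative cosmological constant and conformally flat infinity $S^1\times S^2$. Thus Euclidean black hole uniqueness fails with anti-de Sitter asymptotics, and one such boundary can have arbitrarily many topologically distinct fillings. We also solve the Dirichlet problem on all Calderbank-Singer manifolds: every torus-invariant conformal class on the boundary is a conformal infinity. Both results follow from an existence theorem for conical metrics with prescribed rod lengths. Its proof combines a curvature inequality, a compactness theorem, and a degree which is computed at the anti-self-dual multipole solutions.
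\end{abstract}

\maketitle

\section{Introduction}

By a gravitational instanton we mean a smooth, complete Riemannian 4-manifold with $\Ric=\lambda g$. We are concerned with $\lambda<0$, normalised to $\lambda=-3$, and with Poincar\'e-Einstein metrics. This means that $\eps^2g$ extends smoothly to a compact manifold with boundary, where $\eps$ is a boundary defining function. The conformal class induced on the boundary is the conformal infinity.

For $\lambda=0$, an isometric action of the torus $T^2$ reduces the Einstein equations to a harmonic map problem. This can be solved for any admissible rod structure, at the price of conical singularities \cite{KL}. Sometimes the singularities can be removed. The Chen-Teo instanton on $\CP^2\setminus S^1$ \cite{CT} disproved the Euclidean black hole uniqueness conjecture, and Li and Sun \cite{LS1} extended it to asymptotically flat instantons on manifolds $X_n$ with $b_2=n$.

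For $\lambda\neq0$ the harmonic map no longer decouples. Compact toric examples with $\lambda>0$ and large $b_2$ have nevertheless been constructed recently \cite{LS2,Oz,BL}. For $\lambda<0$, the main source of toric examples has been special geometry: the Pleba\'nski-Demia\'nski family, and the anti-self-dual (ASD) multipole metrics of Calderbank, Pedersen and Singer \cite{CP,CS,ALR}; see \cite{LL} for conformally K\"ahler metrics with one Killing field. Such constructions do not allow the conformal infinity to be prescribed freely. Results which do allow this are perturbative \cite{GL,Lee}, or mainly concern $B^4$ and $S^1\times B^3$ \cite{An08,CG,MWYZ}.

The problem of adding a cosmological constant to the Chen-Teo instanton was studied by Araneda \cite{Ar}. He found that the Chen-Teo ansatz produces only Pleba\'nski-Demia\'nski and ASD metrics. The smooth ASD metrics he obtained live on $B^4$ and on resolutions of cyclic quotient singularities, not on $\CP^2\setminus S^1$. Here we use no ansatz. The ASD multipoles serve instead as the starting point of a degree argument for general toric Einstein metrics.

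\emph{Rod data} are vectors $u_0,\dots,u_{n+1}\in\R^2={\rm Lie}(T^2)$, $n\geq1$, with $\det(u_i,u_{i+1})>0$. The vector $u_i$ is to vanish on the $i$-th rod, and the rods $1,\dots,n$ are finite. A \emph{boundary metric} is a metric
\[
\gamma=a(t)^2\d t^2+G^\infty_{jk}(t)\,\d\theta^j\d\theta^k,\qquad 0\leq t\leq1,
\]
which closes smoothly at $t=0$ and $t=1$ when $u_0$ and $u_{n+1}$, respectively, are given period $2\pi$. We call the data $(u,\gamma)$ \emph{definite} if the $u_i$ lie in an open half-plane. We call them \emph{symmetric} if there is a linear reflection $\sigma$ of $\R^2$ such that $\sigma u_i=u_{n+1-i}$ and $(t,\theta)\mapsto(1-t,\sigma\theta)$ preserves $\gamma$. The length of a rod always means its geodesic length.

\begin{theorem}\label{thm:conical}
Let $(u,\gamma)$ be definite or symmetric. Let $l_1,\dots,l_n>0$, with $l_i=l_{n+1-i}$ in the symmetric case. Then there is a toric Poincar\'e-Einstein metric with rod data $u$ and conformal infinity $[\gamma]$ whose finite rods have lengths $l_i$. It is smooth apart from possible conical singularities along the finite rods.
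\end{theorem}

Suppose that all pairs $(u_i,u_{i+1})$ generate the same lattice. Then $u_{i-1}+u_{i+1}=e_iu_i$ with $e_i\in\mathbb Z$, and the underlying manifold is the linear plumbing $M(e_1,\dots,e_n)$ of 2-spheres with self-intersections $-e_i$. We remove the conical singularities in two situations.

\begin{theorem}\label{thm:dirichlet}
Let $M=M(e_1,\dots,e_n)$ with all $e_i\geq3$. Then every smooth $T^2$-invariant conformal class on the lens space $\partial M$ is the conformal infinity of a smooth toric Poincar\'e-Einstein metric on $M$. The same holds for all symmetric boundary metrics if $|e_i|\geq3$ and $e_i=e_{n+1-i}$, with arbitrary signs.
\end{theorem}

The manifolds with $e_i\geq3$ are those of Calderbank and Singer. There is no smallness assumption and no condition on the Yamabe constant. In particular, the round lens space bounds a smooth Einstein metric on $M$.

For the second situation, let $Y_T$ be the conformally flat manifold
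\begin{equation}\label{YT}
(\R\times S^2,\ \d\tau^2+\d\vartheta^2+\sin^2\vartheta\,\d\phi^2)\,\big/\,(\tau,\phi)\sim(\tau+2\pi T,\phi+\pi).
\end{equation}
Quotients of this kind are the conformal infinities of thermal hyperbolic space and of the Euclidean Kerr-AdS metrics. For even $n$, the Li-Sun manifold is
\[
X_n=M(1,0,\dots,0,1)\cong(\CP^2\setminus S^1)\,\#\,(\tfrac n2-1)(S^2\times S^2).
\]

\begin{theorem}\label{thm:CT}
For every even $n\geq2$ there is $T_n>0$ such that, for all $0<T<T_n$, the manifold $X_n$ carries a smooth toric Poincar\'e-Einstein metric with conformal infinity $Y_T$. Moreover, every positive number is the total length of the finite rods of a smooth toric Poincar\'e-Einstein metric on $X_n$ with conformal infinity $Y_T$ for some $T>0$.
\end{theorem}

The case $n=2$ is a Chen-Teo instanton with $\lambda<0$. As $T\to0$, the number of topologically distinct fillings of $Y_T$ tends to infinity.

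Several ideas come from earlier work. The degree is modelled on those of White \cite{Wh} and Anderson \cite{An08}. Signed counts of conical toric Einstein metrics were used for $\lambda>0$ by Li and Sun \cite{LS2}. That paper also uses maximum principles and identities for the self-dual Weyl tensor (see also \cite{BL}), and \S\ref{sec:local}--\S\ref{sec:ineq} should be regarded as their counterpart for $\lambda<0$. The use of three rod directions, and of Bishop's inequality to exclude bubbles, is from \cite{LS1,LS2}. At the conformal boundary we localise the volume comparison of \cite{DJ,LQS}; for related Liouville theorems see \cite{CG,LW,MWYZ}.

\subsection*{Overview}
In \S\ref{sec:toric} we reduce the Einstein equations to the orbit space. In \S\ref{sec:estimates} we prove a curvature inequality and deduce universal local estimates. Compactness is proved in \S\ref{sec:compact}. In \S\ref{sec:degree} we define the degree and show that it is non-zero, which gives Theorem \ref{thm:conical}. Theorems \ref{thm:dirichlet} and \ref{thm:CT} are proved in \S\ref{sec:GI}. Open cases are listed in \S\ref{sec:final}.

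\section{Einstein 4-manifolds with two commuting isometries}\label{sec:toric}

\subsection{Rod structure}
Let $\overline\Sigma$ be a closed disc whose boundary is divided into consecutive arcs $R_0,\dots,R_{n+1},I$, and put $\Sigma=\overline\Sigma\setminus I$. The rods $R_i$ form the \emph{axis}, and $P_i=R_i\cap R_{i+1}$ are the \emph{turning points}. On ${\rm int}\,\Sigma\times\R^2$ we consider metrics
\begin{equation}\label{metric}
g=h+G_{jk}\,\d\theta^j\d\theta^k,
\end{equation}
where $h$ is a metric on $\Sigma$ and $G$ is a function on $\Sigma$. Let $\beta_i>0$, with $\beta_0=\beta_{n+1}=1$, and put $v_i=u_i/\beta_i$. Near $P_i$, divide $\R^2$ by the lattice with basis $2\pi v_i,2\pi v_{i+1}$ and collapse the corresponding circles over the two rods. Near other points of $R_i$, do the same with any basis containing $2\pi v_i$. We call $g$ \emph{regular} if it is smooth in these charts. On a plumbing, this means that $g$ has cone angle $2\pi\beta_i$ along $R_i$.

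A \emph{solution} is a metric \eqref{metric} with $\Ric=-3g$ which is regular for some $\beta$ and is smoothly conformally compact along $I$, with conformal infinity $[\gamma]$. Solutions are identified under diffeomorphisms of $\overline\Sigma$ which preserve the rods and fix $I$ pointwise. A solution is \emph{symmetric} if it is invariant under $\sigma$ combined with an involution $\iota$ of $\overline\Sigma$ extending $t\mapsto1-t$.

All tensors are taken invariant under translations of $\theta$ and under $\theta\mapsto-\theta$. For such tensors, elliptic estimates and maximum principles apply chart by chart, so no global lattice is needed. Integrals and volumes refer to the measure $\rho\,\d A_h$, where $\rho=\sqrt{\det G}$. Locally, the double of $\Sigma$ across the axis is a fixed surface of $\theta\mapsto-\theta$. Hence $(\Sigma,h)$ is complete, with geodesic rods meeting at right angles.

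\subsection{Local description}\label{sec:local}
Put $\Phi=G/\rho$. This is a map to the hyperbolic plane, with metric $g_\Hy=\frac12{\rm tr}(\Phi^{-1}\d\Phi)^2$. Let $K$ and $\Delta$ be the Gauss curvature and Laplacian of $h$. The Einstein equations are
\begin{equation}\label{einstein}
\Delta\rho=6\rho,\qquad \dv(\rho\,\d\Phi)=0,\qquad
Kh-\nabla^2\log\rho-\tfrac12(\d\log\rho)^2=-3h+\tfrac12\Phi^*g_\Hy .
\end{equation}
Let $D=\frac12(\nabla_1-{\rm i}\nabla_2)$ in an orthonormal frame, regard $\Phi^*T\Hy^2$ as a Hermitian line bundle, and set
\[
p=D\log\rho,\qquad a_+=D\Phi,\qquad a_-=\overline{\bar D\Phi},\qquad q=|\nabla\log\rho|^2=4|p|^2 .
\]
Then \eqref{einstein} becomes
\begin{equation}\label{first}
\bar Dp=\tfrac32-|p|^2,\qquad Dp=-\tfrac12(p^2+a_+a_-),\qquad \bar Da_\pm=-\tfrac12(\bar pa_\pm+p\bar a_\mp),
\end{equation}
together with
\[
2K=F_++F_-,\qquad F_\pm:=|a_\pm|^2-|p|^2 .
\]
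Define $W_\pm=F_\pm+1$ and $Q_\pm=Da_\pm+pa_\pm$. With $B=\frac12G^{-1}\d G$, the mixed curvature of \eqref{metric} is given by $-(\nabla B+B\otimes B)$, and the normal curvature of $\Sigma$ by $[B_1,B_2]$. For a suitable orientation of $\Hy^2$, it follows that $F_\pm=R_{1212}\pm R_{1234}$, and that the half-Weyl operator $\Wy^\pm$ has eigenvalues
\[
W_\pm,\qquad -\tfrac12W_\pm+|Q_\pm|,\qquad -\tfrac12W_\pm-|Q_\pm|.
\]
In particular, $F_\pm$ extends to a smooth even function across the rods.

The Ricci identity reads $[\bar D,D]a_\pm=\frac12\big(K\pm(|a_+|^2-|a_-|^2)\big)a_\pm$. Differentiating $W_\pm$ and $Q_\pm$ with the help of \eqref{first}, and omitting the sign, we obtain
\begin{equation}\label{bianchi}
DW=\bar aQ-\tfrac32pW,\qquad \bar DQ=\tfrac34Wa-\tfrac12\bar pQ .
\end{equation}
Apply $4\bar D$ to the first equation and use $\bar D\bar a=\bar Q-\bar p\bar a$. This gives
\begin{equation}\label{weitz}
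\Delta W+3\nabla\log\rho\cdot\nabla W+12W=3W^2+4|Q|^2=2|\Wy^\pm|^2 .
\end{equation}
The left side equals $\rho^{-1}\dv(\rho\nabla W+2W\nabla\rho)$. Finally, where $p\neq0$, \eqref{first} gives
\begin{equation}\label{Dq}
Dq=p\big(6-\tfrac12q(3+\omega)\big),\qquad \omega:=a_+a_-/p^2 .
\end{equation}
For a Ricci-flat metric, \eqref{bianchi} and \eqref{weitz} hold with $W=F$ and without the term $12W$.

\subsection{Identities on the rods}
On $R_i$, let $s$ be arclength, increasing towards $R_{i+1}$, and let $N=|\nabla\rho|$. There $|\xi|=|\det(v_i,\xi)|N$ for $\xi\in\R^2$. By rotational symmetry, the curvature operator $\Wy^\pm-1$ on $\Lambda^\pm$ has $F_\pm$ as a double eigenvalue. Its third eigenvalue $\kappa_\pm$, and the Gauss curvature of the surface over the rod, are therefore
\begin{equation}\label{kappa}
\kappa_\pm=-3-2F_\pm,\qquad -N''/N=\tfrac12(\kappa_++\kappa_-).
\end{equation}

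Choose the orientation so that $v_i,v_{i+1}$ act at $P_i$ as the standard rotations of $\mathbb C^2$. Along a rod, $\nabla\xi$ rotates the tangent and normal planes of that surface. Let $\mu(\xi)$ be the sum of the two angular velocities. The self-dual part of the Killing identity $\nabla_X\nabla\xi=R(X,\xi)$ gives
\begin{equation}\label{mu}
\d\mu(\xi)=\kappa_+\det(v_i,\xi)\,N\,\d s\quad\text{on }R_i,\qquad \mu(v_i)=\mu(v_{i+1})=1\quad\text{at }P_i .
\end{equation}
For a plumbing, take $\xi=u_{i+1}=e_iu_i-u_{i-1}$ and integrate over $R_i$. Reversing the orientation changes the sign of $e_i$, so
\begin{equation}\label{k}
k_i:=|e_i|\beta_i-\beta_{i-1}-\beta_{i+1}=-\int_{R_i}\kappa_\pm|u_{i+1}|\,\d s\qquad\text{if }\pm e_i\geq0 .
\end{equation}

\section{A curvature inequality and its consequences}\label{sec:estimates}

\subsection{The inequality}\label{sec:ineq}

\begin{proposition}\label{prop:F}
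Every solution satisfies $F_\pm\leq0$ and $q\geq3$.
\end{proposition}

\begin{proof}
At infinity, $F_\pm\to-1$ and $\liminf q\geq4$. At the axis, $q\to\infty$. Let $F_*=\max(0,\sup F_+,\sup F_-)$. We first show that
\begin{equation}\label{qlow}
q\geq3-F_* .
\end{equation}

Suppose that $\rho$ has interior critical points. They cannot all be non-degenerate minima. Otherwise the downward gradient flow would split ${\rm int}\,\Sigma$ into two non-empty open sets: the points attracted to a minimum, and those along whose trajectories $\rho$ falls below every critical value. At a critical point, $\nabla^2\log\rho$ has eigenvalues $3\pm|a_+a_-|$. So $|a_+a_-|\geq3$ at one of them. Hence $F_*\geq3$, and \eqref{qlow} is trivial.

If there are no critical points and $\inf q<4$, then $q$ has a positive interior minimum. There \eqref{Dq} gives $12=q(3+\omega)\leq4q+4F_*$. This proves \eqref{qlow}.

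Now suppose $F_*>0$, and let $F=F_\pm$ attain this value. Where $F>0$, \eqref{bianchi} gives $4|Q|^2=|2\nabla W+3W\nabla\log\rho|^2/(q+4F)$. Substitute in \eqref{weitz} and discard the term in $|\nabla W|^2$:
\begin{equation}\label{maxpr}
\Delta F+\Big(3-\frac{12W}{q+4F}\Big)\nabla\log\rho\cdot\nabla F\ \geq\ \frac{12WF\,(q+F-3)}{q+4F}.
\end{equation}
At a maximum on the axis, $\nabla\log\rho\cdot\nabla F$ tends to the second normal derivative of $F$, or to $\Delta F$ at a turning point. The left side then has a non-positive limit, while the right side tends to $3WF>0$. So the maximum is interior. Near it, the right side is at least $-C(F_*-F)$, by \eqref{qlow}. The strong maximum principle gives $F\equiv F_*$, which contradicts $F\to-1$. Thus $F_*=0$.
\end{proof}

It follows that $K\leq0$, $|\omega|\leq1$ and $\kappa_\pm\geq-3$. In particular, $\Sigma$ is a CAT(0) surface.

The last equation in \eqref{einstein} says that the four-dimensional Bakry-\'Emery tensor of $(\Sigma,h,\rho\,\d A)$ is at least $-3h$. The interior of $\Sigma$ is convex. Hence the Laplacian and Bishop-Gromov comparisons hold as on a 4-manifold with $\Ric\geq-3$. So does the local Sobolev inequality, given a lower volume bound \cite{SC}.

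\subsection{Local estimates}
Put $\delta=q^{-1/2}\leq1/\sqrt3$, and let $\nu=\delta\nabla\log\rho$ be the unit gradient of $\rho$. From \eqref{Dq} and $\Delta\log\rho=6-q$ we get
\begin{equation}\label{flow}
\begin{gathered}
|\nabla\delta|=\big|\tfrac14(3+\omega)-3\delta^2\big|\leq1,\qquad
\nu(\delta)=\tfrac14(3+{\rm Re}\,\omega)-3\delta^2\geq\tfrac12-3\delta^2,\\
\dv(\delta\nu)=\tfrac12(1+{\rm Re}\,\omega)\geq0 .
\end{gathered}
\end{equation}
Thus $\nu(\delta)>\frac14$ while $\delta\leq\frac14$, and $\delta\geq\frac14\min(s,1)$ at the end of a flow line of $\nu$ of length $s$. Every forward flow line leaves all compact sets, since $\nu(\log\rho)\geq\sqrt3$. For a unit vector $X$ we have $|\d\Phi(X)|\leq|a_+|+|a_-|\leq1/\delta$. Hence, as quadratic forms,
\begin{equation}\label{Gmono}
-2G/\delta\leq X(G)\leq2G/\delta,\qquad \nu(G)\geq0 .
\end{equation}

\begin{proposition}\label{prop:local}
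The following hold for all solutions, with universal constants.
\begin{enumerate}
\item[(a)] If $d_0$ is the distance to the axis, then $\frac14\min(d_0,1)\leq\delta\leq d_0$.
\item[(b)] If a curve of length $s<\frac14$ joins $R_a$ to $R_b$, $a<b$, then $P_a,\dots,P_{b-1}$ lie within $4s$ of it.
\item[(c)] If $r\leq1$, $\delta(x)\geq r/R$ and $d(x,y)\leq Rr$, then $G(y)\leq C(R)\,G(x)$.
\item[(d)] $|\nabla^m\Rm|\leq C_mr^{-2-m}$, where $r$ is the minimum of $1$ and the distance to the turning points.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The function $\delta$ is 1-Lipschitz and vanishes on the axis. If $\delta<\frac14$, the backward flow reaches the axis within length $4\delta$.

(b) The curve cuts off a compact region containing these turning points. Flow lines starting near them must cross the curve, on which $\delta\leq s$.

(c) Push the geodesic from $x$ to $y$ along the flow for length $r$. Its image is a connected subset of $B(x,(R+1)r)$ on which $\delta\geq r/4$. By Bishop-Gromov it is covered by $C(R)$ balls of radius $r/8$ centred on it. Apply the first part of \eqref{Gmono} on these balls and on the flow line from $x$. Apply the second part on the flow line from $y$.

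(d) We use the following observation. On large balls with bounded curvature which meet at most one rod, the metrics subconverge smoothly after a linear change of the $\theta^j$. Indeed, the derivatives of curvature are bounded since $g$ is Einstein. The double of $\Sigma$ across the rod is CAT(0), so normal coordinates are available. The Killing fields solve the Jacobi equation along geodesics of $\Sigma$, and $G$ remains non-degenerate off the axis by (a) and \eqref{Gmono}.

If (d) fails for $m=0$, the usual choice of points and rescaling gives metrics with $\lambda\to0$, with $|\Rm|=1$ at the base point, and with $|\Rm|\leq4$ on balls of diverging radius containing no turning points. By (b), at most one rod stays at bounded distance. We obtain a complete, non-flat, Ricci-flat limit with $W_\pm=F_\pm\leq0$.

If the limit has no rod, then $q\equiv0$ by (a), and so $W_\pm\equiv0$. If it has one, then $N''=(F_++F_-)N\leq0$ and $N>0$ on a whole line. So $N$ is constant and $W_\pm=0$ on the rod. By \eqref{weitz}, $W_\pm$ is a subsolution of $\Delta+3\nabla\log\rho\cdot\nabla$. This is a smooth elliptic operator if the distance to the rod is regarded as the radius in $\R^4$. The strong maximum principle again gives $W_\pm\equiv0$.

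In both cases \eqref{weitz} shows that the limit is flat, a contradiction. The case $m>0$ follows by elliptic estimates.
\end{proof}

By (b), (d) and the observation in the proof, solutions have uniformly bounded geometry at scale $r$, up to linear changes of the $\theta^j$. In particular, near a point of $R_i$, $|v_i|$ is comparable to the distance from $R_i$ on that scale. Together with (c), this gives:
\begin{equation}\label{vi}
\text{if $R_i$ has length at least $1$, then $|v_i|\leq C(R)$ within distance $R$ of $R_i$.}
\end{equation}

\section{Compactness}\label{sec:compact}

Let $\mathsf P$ be the Schouten endomorphism of $\gamma$, and define
\[
g_\gamma=\eps^{-2}\Big(\d\eps^2+\gamma\big((1-\tfrac12\eps^2\mathsf P)\,\cdot\,,(1-\tfrac12\eps^2\mathsf P)\,\cdot\,\big)\Big).
\]
Its curvature differs from that of $\Hy^4$ by $O(\eps^3)$, with all derivatives. If $\eps$ is the geodesic defining function of a solution $g$ with boundary metric $\gamma$, the Fefferman-Graham expansion gives $|g-g_\gamma|=O(\eps^3)$ and $|\Wy|=O(\eps^3)$. The constants here depend on $g$, and we need uniform ones. We omit the index of a sequence and pass to subsequences freely.

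\begin{proposition}\label{prop:compact}
Consider a sequence of solutions, with $n$ fixed, for which $u_0,u_{n+1}$ have non-zero limits and $\gamma$ converges smoothly. Assume one of the following:
\begin{enumerate}
\item[(A)] the $l_i$ are bounded, and the limits of $u_0,u_{n+1}$ are linearly independent;
\item[(B)] the $l_i$ are bounded, and the solutions are symmetric;
\item[(C)] the $\beta_i$ are bounded, and the $u_i$ are fixed and pairwise linearly independent.
\end{enumerate}
Then the following hold, with constants independent of the index.
\begin{enumerate}
\item[(i)] In suitable coordinates, $|\nabla^m(g-g_\gamma)|\leq C_m\eps^{5/2}$ on a collar $\{\eps\leq\eps_0\}$.
\item[(ii)] The complement of this collar in $\Sigma$, called the core, has bounded diameter. On the core, $G\leq C$ and $\int|K|\,\d A\leq C$, and $G$ is bounded below wherever $\delta$ is.
\item[(iii)] If in addition $u$ converges to rod data and the $l_i$ are bounded below, then a subsequence converges to a solution, with $\beta_i$ converging in $(0,\infty)$.
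\end{enumerate}
\end{proposition}

\subsection{Conformal boundary}
We prove (i). Extend the geodesic defining function to $\Sigma$ by $\eps(x)=\inf_y\eps(y)e^{d(x,y)}$, with $y$ ranging over a thin collar. Every point lies on a ray to infinity along which $-\log\eps$ grows at unit speed. Put
\[
\Lambda=\max\Big(1,\ \max_\Sigma\ \eps^{-5/2}\min(1,|\Wy|)\Big),\qquad \eps_*=c\Lambda^{-2/5},
\]
with $c$ small and fixed.

\smallskip
\emph{Step 1: in suitable coordinates,}
\begin{equation}\label{collar}
|\nabla^m(g-g_\gamma)|\leq C_m\Lambda\eps^{5/2}\qquad\text{for }\eps\leq\eps_* .
\end{equation}
Follow a normal geodesic from infinity, parametrised by $b=-\log\eps$. While $\eps\leq10\eps_*$ we have $|\Wy|\leq\Lambda e^{-5b/2}$ along it. In a parallel frame, the Jacobi fields satisfy
\[
Y(b)=e^b-\tfrac12e^{-b}\mathsf P+\int_b^\infty\sinh(b'-b)\,E(b')Y(b')\,\d b',\qquad |E|\leq C|\Wy| .
\]
Hence $\eps Y=1-\frac12\eps^2\mathsf P+O(\Lambda\eps^{5/2})$. There are no focal points, and the level sets are strictly convex. There are no cut points either: at a first one, two strictly convex level sets would touch with opposite normals, and so would have crossed earlier. This proves \eqref{collar} for $m=0$.

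Write $\epsilon_1=\Lambda\eps^{5/2}$. On balls of a fixed radius, each of $g$ and $g_\gamma$ is $O(\epsilon_1)$-close to the hyperbolic metric in every $C^m$, in its own normal coordinates. For $g$ this follows from elliptic estimates for $\Wy$. The identity map distorts distances by $O(\epsilon_1)$, so it is uniformly $O(\epsilon_1)$-close to a hyperbolic isometry. Now smooth this map at a fixed scale by centres of mass \cite{Ka}. The smoothing is equivariant and reproduces hyperbolic isometries. So the new map is $O(\epsilon_1)$-close to that isometry in every $C^m$. This gives \eqref{collar}.

\smallskip
It remains to bound $\Lambda$. Suppose that $\Lambda\to\infty$, with the maximum attained at $x$. Then $\eps(x)\leq\eps_*/c\to0$. Let $y$ be a point of the collar on the ray from $x$, at bounded distance from $x$, and put $\eta=\eps(y)$. Reversing the order of the rods if necessary, assume $t(y)\leq\frac12$. Let $S=R_1\cup\dots\cup R_{n+1}$.

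\smallskip
\emph{Step 2: $d(x,S)\to\infty$.}
Otherwise some rod $R_i$ with $i\geq1$ and of length at least $1$ stays at bounded distance from $y$. In cases (A) and (B) we can take $i=n+1$. By \eqref{vi} and \eqref{collar}, $|v_i|_\gamma\leq C\eta$ at $t(y)$. In cases (A) and (C) this is impossible, since $|v_i|_\gamma$ is bounded below on $t\leq\frac12$.

In case (B) it forces $t(y)\leq C\eta$. So the point $y_0\in R_0$ with $\eps=\eta$ is at bounded distance from $R_{n+1}$. A path between them crosses the fixed curve of $\iota$, hence $d(y_0,\iota y_0)\leq C$. Let $Z$ be the union of the geodesic from $y_0$ to $\iota y_0$ and the parts of $R_0,R_{n+1}$ on which $\eps\leq\eta$. For a small fixed $c'$, the set
\[
\Omega=\{\tfrac14\leq t\leq\tfrac34,\ c'\eta\leq\eps\leq2c'\eta\}
\]
lies between $Z$ and infinity. Its volume is comparable to $\eta^{-3}$, and $\rho\leq C\eta^{-2}$ on it.

Follow the backward flow of $\nu$ from a point of $\Omega$ until it first comes within distance $1$ of $Z$, say at $x'$. Then $\delta(x')\geq\frac14$. Also $x'$ is at bounded distance from a point $y_m\in R_0\cup R_{n+1}$ with $\eps=e^{-m}\eta$, for some integer $m\geq0$. By \eqref{collar} and Proposition \ref{prop:local}(c), both $\rho(x')$ and $\Vol B(y_m,1)$ are comparable to $e^m/\eta$. Since $\nu(\log\rho)\geq\sqrt3$, the flow line has length at most $(\log\eta^{-1}-m)/\sqrt3+C$. Bishop-Gromov now gives
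\[
\Vol\Omega\leq C\sum_{m\geq0}\frac{e^m}{\eta}\,(\eta e^{m})^{-\sqrt3}\leq C\eta^{-1-\sqrt3}.
\]
As $1+\sqrt3<3$ and $\eta\to0$, this is a contradiction.

\smallskip
\emph{Step 3: $|\Wy|(x)\to0$.}
Over $\Sigma\setminus S$, use the lattice generated by $2\pi u_0$ and a fixed transverse vector. This gives a smooth, incomplete Einstein 4-manifold $M^\circ$. Lift $x$ to $M^\circ$ and let $r$ be the distance from it. For boundary points $z$ with $t<\frac34$, define the monotone limit
\[
w(z)=\lim_{\eps\to0}\eps\,e^{r(z,\eps)} .
\]
Then $w\geq\eps(x)$, with equality at the end point $z_0$ of the ray from $x$.

A path from $S$ to $(z,\eps)$ either crosses the whole collar or travels inside it from $t=1$ to $t<\frac34$. In both cases its length is at least $\log(\eps_*/\eps)$. Therefore, over the open set $U=\{w<\eps_*e^{d(x,S)}\}$ and for small $\eps$, the distance $r$ is realised by geodesics of $M^\circ$. Since $\nabla^2b=(1+O(\eps^2))(g-\d b^2)$, these geodesics make an angle $O(\eps)$ with $\nabla b$. So on $U$ the limit is locally uniform and $w$ is locally Lipschitz.

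Over a compact set $U'\subset U$, the region $\{r\leq R\}$ has volume asymptotic to $\frac13e^{3R}\int_{U'}w^{-3}$. The hyperbolic ball has volume asymptotic to $\frac{\pi^2}{12}e^{3R}$. Bishop's comparison along the minimising geodesics gives
\begin{equation}\label{volw}
\int_Uw^{-3}\,\d{\rm vol}_\gamma\leq\frac{\pi^2}{4}\,\frac{\Vol_{M^\circ}B(x,1)}{\Vol_{\Hy^4}B(1)}\leq\frac{\pi^2}4 .
\end{equation}

Suppose that a smooth positive function $\tilde w\leq w$ touches $w$ at $z\in U$. Let $\tilde\eps$ and $\tilde R$ be the geodesic defining function and the scalar curvature of $\tilde w^{-2}\gamma$. The function $r+\log\tilde\eps$ is non-increasing along the outgoing normal geodesics of $\tilde\eps$, with limit $\log(w/\tilde w)$. So it is non-negative near $z$. Along a limit of minimising geodesics from $x$ to $(z,\eps)$ it is non-decreasing with limit $0$, so it vanishes there. Laplacian comparison on this geodesic gives
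\[
3+\tfrac14\tilde R\,\tilde\eps^2+O(\tilde\eps^3)=-\Delta_g\log\tilde\eps\leq3\coth r=3+6\tilde\eps^2+O(\tilde\eps^4).
\]
Thus $\tilde R(z)\leq24$.

Now rescale $\gamma$ by $\eps(x)^{-2}$, so that it converges to Euclidean $\R^3$ around $z_0$. Put $f=(\eps(x)/w)^{1/2}$. Then $f\leq1=f(z_0)$, and on $U$ we have
\[
-8\Delta_\gamma f+R_\gamma f\leq24f^5
\]
in the viscosity sense, hence in distributions. By Step 2, $U\supset\{f>c_1\}$ with $c_1\to0$. The functions $\max(f,2c_1)$ are therefore bounded subsolutions, up to an error tending to zero. They subconverge in $L^6_{\rm loc}(\R^3)$ to some $f_\infty\in H^1_{\rm loc}$ with $-\Delta f_\infty\leq3f_\infty^5$. The mean value inequality at $z_0$ shows that $f_\infty\neq0$, and \eqref{volw} shows that $f_\infty\in L^6$.

Multiply the inequality by $f_\infty$ and a cut-off, and integrate. The cut-off error tends to zero by H\"older's inequality. With the sharp Sobolev inequality we obtain
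\[
3(\pi/2)^{4/3}\|f_\infty\|_6^2\leq\|\nabla f_\infty\|_2^2\leq3\|f_\infty\|_6^6,
\]
that is, $\|f_\infty\|_6^6\geq\pi^2/4$. Hence the volume ratio in \eqref{volw} tends to $1$. Einstein balls of almost maximal volume have bounded curvature near the centre \cite{An90}, and the limit is hyperbolic by the equality case of Bishop's theorem. So $|\Wy|(x)\to0$.

\smallskip
\emph{Step 4: the linear limit.}
We now have $|\Wy|(x)=\Lambda\eps(x)^{5/2}\to0$, so $\eps(x)/\eps_*\to0$. Around $x$, the metrics $g_\gamma$ converge to the half-space $\Hy^4$ with height function $\mathsf y=\eps/\eps(x)$. By \eqref{collar}, $(g-g_\gamma)/|\Wy|(x)$ subconverges smoothly to a tensor $\psi$ with $|\nabla^m\psi|\leq C_m\mathsf y^{5/2}$. The curvature error of $g_\gamma$ disappears in this limit, because $\eps(x)^3/|\Wy|(x)\to0$. So $\psi$ solves the linearised Einstein equation, and its linearised Weyl tensor is non-zero.

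On $\Hy^4$, consider $\nabla^*\nabla+3$ on vector fields and $\mathcal L=\nabla^*\nabla-2\mathring R$ on symmetric tensors. Both are invertible on $L^2$, with Green kernels that are $O(e^{-sd})$ at large distance $d$ for every $s<3$ \cite[Ch.~5]{Lee}. The integral of $\mathsf y^{5/2}$ over a sphere of radius $d$ is at most $Ce^{5d/2}$ times its value at the centre. Hence both operators are invertible on tensors of size $O(\mathsf y^{5/2})$. Use the first to put $\psi$ in Bianchi gauge by subtracting a Lie derivative. The result lies in the kernel of $\mathcal L$, so it vanishes. Thus $\psi$ is a Lie derivative of the hyperbolic metric, a contradiction. This proves (i).

\subsection{Global structure}
The core is bounded by part of the axis and by an arc $\Gamma$ of bounded length and curvature. Integrate $\dv(\delta\nu)$ over it. Since $\delta$ vanishes on the axis, \eqref{flow} gives
\[
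\int_{\rm core}(1+{\rm Re}\,\omega)\,\d A\leq\tfrac2{\sqrt3}\,{\rm length}(\Gamma).
\]
The integrand is non-negative, and $\omega=1$ on the rods. By bounded geometry, the integrand is at least $1$ on a strip of fixed width along the part of the axis at distance at least $1$ from the turning points. So the core has bounded perimeter. Distance functions on $\Sigma$ are convex, so it has bounded diameter. The bounds on $G$ follow from (i) and Proposition \ref{prop:local}(c), and the bound on $\int|K|$ from Gauss-Bonnet. This proves (ii).

It follows that a subsequence converges smoothly away from the limits of the turning points. We say that a rod \emph{survives} if its length does not tend to zero. On a surviving rod, $v_i$ subconverges to a non-zero vector. Indeed, both $|v_i|$ and $G$ are bounded above and below at a point at small fixed distance from the rod, away from its ends. By (i), the limit metric has a $C^2$ conformal compactification with smooth boundary metric. In dimension four this implies smooth conformal compactness \cite{CDLS}.

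In the situation of (iii) all rods survive, so the $\beta_i$ converge in $(0,\infty)$. A ball of fixed radius around $P_i$ is then a smooth Einstein manifold with volume bounded below. If its curvature were unbounded, it would concentrate at $P_i$, by Proposition \ref{prop:local}(d). Rescaling would give a complete, non-flat, Ricci-flat manifold with Euclidean volume growth. Its orbit space is a quadrant, so it is diffeomorphic to $\R^4$. A complete Ricci-flat 4-manifold with Euclidean volume growth is ALE \cite{CN,BKN}. Here the group at infinity is trivial, so Bishop's theorem shows that it is flat, a contradiction. The convergence is therefore smooth in all charts. This proves (iii), and Proposition \ref{prop:compact}. \qed

\subsection{Collapsing rods}
We also need to understand the limit when some rods do not survive.

\begin{proposition}\label{prop:neck}
In the limit above, let $R_a,R_b$ be consecutive surviving rods, meeting at a point $o$. If $v_a,v_b$ are linearly independent, the limit is regular at $o$, as a turning point with these vectors. Otherwise $v_b=\pm v_a$, and $r^{-4}\Vol B(o,r)\to\infty$ as $r\to0$.
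\end{proposition}

\begin{proof}
By Proposition \ref{prop:local}, a small circle of radius $r$ around $o$ is an arc from $R_a$ to $R_b$ of length $O(r)$, along which the geometry is bounded at scale $r$. Since $|F_\pm|\leq2|K|$ is integrable, $F_\pm=o(r^{-2})$ and $\nabla F_\pm=o(r^{-3})$. We also have $|a_\pm|^2=|p|^2+F_\pm$ and $|p|\geq1/(2r)$. So \eqref{bianchi} gives $Q_\pm=o(r^{-2})$. Hence $|\Rm|=o(r^{-2})$. By Proposition \ref{prop:local}(c), $|v_a|$ and $|v_b|$ are $O(r)$.

In the independent case, the punctured ball is a smooth Einstein manifold diffeomorphic to $S^3\times(0,1)$. Its volume growth is comparable to $r^4$: from above since $\rho\leq C|v_a||v_b|$, and from below by Bishop-Gromov. Its dyadic annuli are connected and have uniformly bounded geometry and diameter after rescaling, so the Sobolev inequality holds. The Chern-Gauss-Bonnet formula on $\{r_1\leq r\leq r_0\}$ has bounded boundary terms, so $\Rm\in L^2$. Under these conditions an Einstein metric extends over the puncture as a smooth orbifold metric \cite[Theorem 5.1]{BKN}. The link is $S^3$, so the extension is smooth.

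In the dependent case, $|\nabla\nabla v_a|\leq C|\Rm||v_a|=o(1/r)$. So $|\nabla v_a|$ changes by $o(1)$ along the arc. Since $|\nabla v_i|$ takes the same constant value on each $R_i$, we get $v_b=\pm v_a$.

Suppose that $r^{-4}\Vol B(o,r)$ does not tend to infinity. By Bishop-Gromov and Proposition \ref{prop:local}(c), $\rho$ is then comparable to $r^2$ where $\delta$ is comparable to $r$. The same holds on a tangent cone, which is flat. There $v_a$ is a rotation about a plane, and both $|v_a|$ and $\rho/|v_a|$ are affine functions on the orbit space, a flat sector. The first vanishes on both sides, so the sector is a half-plane. The second is positive and has zero normal derivative on the boundary, so it is constant. Hence $\rho$ grows linearly, a contradiction.
\end{proof}

\section{The degree}\label{sec:degree}

\subsection{Preliminaries}
We recall the deformation theory of \cite{GL,Bi00,Lee,An08,An10} and check that it applies here. In the symmetric case all tensors are required to be symmetric, and the vectors $l,\beta,k$ have $\lceil n/2\rceil$ independent components. In both cases $u_0,u_{n+1}$ are independent or equal up to sign. So, with a suitable lattice, a neighbourhood of infinity is an ordinary conformally compact end.

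Fix a solution $g$ and a finite-dimensional smooth family of data $\mathsf d=(u,\gamma,\beta)$, in which $\beta$ varies freely. Extend $g$ to a family of regular metrics $g_{\mathsf d}$ with these data and with $\Ric+3g_{\mathsf d}=O(\eps^2)$. The charts for different data are related by linear changes of $\theta$, so a partition of unity on $\overline\Sigma$ identifies their tensor bundles. We use the weighted H\"older spaces $\eps^{7/4}C^{m,\alpha}$, with $m$ large. They define the topology on solutions, and the convergence in Proposition \ref{prop:compact}(iii) holds in this topology.

By the slice theorem in Bianchi gauge, and by \cite{CDLS}, the solutions near $g$ correspond bijectively to the small zeros of
\begin{equation}\label{gauged}
(\mathsf d,\psi)\longmapsto\Ric(g')+3g'+\delta^*_{g'}B_{g_{\mathsf d}}g',\qquad g'=g_{\mathsf d}+\psi .
\end{equation}
Here $B$ is the Bianchi operator and $\delta^*$ is the symmetrised covariant derivative. The derivative in $\psi$ at $g$ is $\frac12\mathcal L$.

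Near infinity, $2\mathring R\leq2+o(1)$ and $-\Delta_g\eps^{7/4}=(\frac{35}{16}+o(1))\eps^{7/4}$. By the maximum principle, $\mathcal L-s$ becomes invertible after adding a large compactly supported potential, for any $s<\frac3{16}$. So $\mathcal L$ is Fredholm of index zero. It is self-adjoint in $L^2$, and its spectrum below $\frac18$ consists of finitely many eigenvalues, with eigenvectors in our space.

Variations of $\gamma$ span the cokernel, by the following argument of Anderson \cite{An08,An10}. Suppose that $\psi\in\ker\mathcal L$ is orthogonal to their images. It is transverse and trace-free, and Green's formula shows that its leading coefficient, at order $\eps^3$, vanishes. An infinitesimal Einstein deformation which is $o(\eps^3)$ is a Lie derivative near infinity \cite{Bi08}. So $\psi=\delta^*X$ there, with $X$ invariant and decaying. Since $g$ and $\psi$ are analytic and $\Sigma$ is simply connected, $X$ extends globally. Then $(\nabla^*\nabla+3)X=0$, so $X=0$ and $\psi=0$.

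Consequently, after adding finitely many parameters to $\gamma$, a neighbourhood of any compact set of solutions is a smooth manifold of the same dimension as the parameter space. It is canonically oriented, as in \cite{Wh,An08}. To see this, let $E$ be the span of the eigenvectors of $\mathcal L$ below a small positive number outside the spectrum. Then $E$ is locally a vector bundle, and the determinant line of $\mathcal L$ is the trivial line $\det E\otimes\det E^*$. Its orientation does not depend on the number chosen. Where $\mathcal L$ is invertible, the projection to the data has sign $(-1)^{{\rm ind}\,\mathcal L}$, where ${\rm ind}$ counts negative eigenvalues.

Let $\Theta$ be a continuous map from an open set of solutions to a Euclidean space whose dimension is that of the original family of data, and suppose that $\Theta^{-1}(0)$ is compact. Our maps are functions of $u,\beta,l$, so they extend to the enlarged family. Define $\deg\Theta$ as the Brouwer degree at zero of $\Theta$ together with the added parameters. It does not depend on the enlargement. It is additive, it is invariant under homotopies of $\Theta$ and of the data with compact total zero set, and it vanishes if $\Theta$ has no zeros.

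For fixed $(u,\gamma)$, consider $\deg(l-l^0)$. It is defined by Proposition \ref{prop:compact}. Write $u_i=r_i(\cos\varphi_i,\sin\varphi_i)$ with $0<\varphi_{i+1}-\varphi_i<\pi$. Definiteness means $\varphi_{n+1}-\varphi_0<\pi$. Symmetry means $r_{n+1-i}=r_i$ and $\varphi_{n+1-i}=-\varphi_i$, in a suitable basis. These conditions are convex, and so is the set of boundary metrics for given $u$. By Proposition \ref{prop:compact}, cases (A) and (B), the degree is constant along paths of data and lengths. Hence, for each $n$ and in each of the two classes,
\[
\mathcal N:=\deg(l-l^0)
\]
is independent of $u$, $\gamma$ and $l^0$.

\subsection{Multipoles}
We compute $\mathcal N$ for the rod data
\begin{equation}\label{base}
u_i=\big(1,\ i-\tfrac{n+1}2\big),
\end{equation}
which are definite and symmetric, with all $e_i=2$. Let $\gamma_0$ be the round metric on $S^3$ whose standard rotations are $u_0,u_{n+1}$.

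\begin{proposition}\label{prop:small}
There are $l_*>0$ and a neighbourhood $\mathcal U$ of $\gamma_0$ such that every solution with rod data \eqref{base}, $\gamma\in\mathcal U$ and $\max l_i\leq l_*$ satisfies $|\Wy^+|\leq\frac12$.
\end{proposition}

\begin{proof}
Take a sequence with $\gamma\to\gamma_0$ and $l\to0$. By Propositions \ref{prop:compact} and \ref{prop:neck}, it converges away from one point $o$ to a smooth Poincar\'e-Einstein metric with round conformal infinity. Such a metric is hyperbolic \cite{Qi}. So $\Wy\to0$ uniformly outside any fixed ball $\Omega$ around $o$.

Let $\Gamma$ be the arc bounding $\Omega$, with end points $y_0\in R_0$ and $y_1\in R_{n+1}$ and outward normal $\mathbf n$. Integrate \eqref{weitz} over $\Omega$. On the axis, $-2W_+=\kappa_++1$, so
\begin{equation}\label{L2}
2\int_\Omega|\Wy^+|^2\rho\,\d A=\int_\Gamma(\rho\,\partial_{\mathbf n}W_++2W_+\partial_{\mathbf n}\rho)\,\d s+\int_{y_0}^{y_1}(\kappa_++1)N\,\d s .
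\end{equation}
Since $\Delta\rho>0$, we have $\int_{y_0}^{y_1}N\,\d s\leq\int_\Gamma\partial_{\mathbf n}\rho\,\d s$. Next apply \eqref{mu} to $\xi=(0,1)=u_{i+1}-u_i$. We have $\det(v_i,\xi)=1/\beta_i$, and $\mu(\xi)=\beta_{i+1}-\beta_i$ at $P_i$. Summation by parts gives
\[
\int_{y_0}^{y_1}\kappa_+N\,\d s=\mu(\xi)\Big|_{y_0}^{y_1}-\sum_{i=0}^n(\beta_{i+1}-\beta_i)^2\leq\mu(\xi)\Big|_{y_0}^{y_1}.
\]
Thus the right side of \eqref{L2} is bounded above by quantities evaluated on $\Gamma$. They converge to their values in $\Hy^4$, which tend to zero with the radius of $\Omega$. Hence $\Wy^+\to0$ in $L^2$ on the core.

On an Einstein manifold with $\lambda=-3$ one has $\Delta_g|\Wy^+|\geq-C|\Wy^+|-C|\Wy^+|^2$. The Sobolev constant on the core is uniform, by Proposition \ref{prop:compact}(ii). Moser iteration gives $\sup|\Wy^+|\to0$.
\end{proof}

The Weitzenb\"ock formula of Biquard and Rollin \cite[(4.6)]{BR} shows that, on trace-free symmetric tensors $\Lambda^-\otimes\Lambda^+$, the operator $\mathcal L+2(\Wy^+-1)$ is non-negative; see also \cite{FKS}. On pure traces, $\mathcal L=\nabla^*\nabla+6$. So $\mathcal L$ is positive definite for every solution in Proposition \ref{prop:small}.

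For these solutions we also have $\kappa_+\leq-\frac12$. By \eqref{k} and Proposition \ref{prop:compact}(ii), after shrinking $\mathcal U$,
\[
0<k_i\leq Cl_i,\qquad\text{and}\qquad \max k_i\geq k_*>0\quad\text{whenever }\max l_i=l_* .
\]
Let $k^0$ have positive components smaller than $\min(k_*,l_*)$. The zeros of $(1-s)l+sk-k^0$, $0\leq s\leq1$, in $\{\max l_i\leq l_*\}$ have lengths bounded below, and they avoid $\max l_i=l_*$. Therefore $\mathcal N$ is the degree of $k-k^0$ on $\{\max l_i<l_*\}$. The map $\beta\mapsto k$ is affine with positive determinant, and $\mathcal L>0$. So every zero counts $+1$, and it suffices to exhibit one, for some $\gamma\in\mathcal U$ and some such $k^0$.

Take $\beta_i=1+\epsilon\,i(n+1-i)$ with $\epsilon>0$ small, so that $k_i=2\epsilon$. The concave function $\min_i\langle v_i,(1,-\zeta)\rangle$ has $n+1$ corners, at points $\zeta_i=\epsilon(2i-n)+O(\epsilon^2)$. It is the value at $\hat\rho=0$ of
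\[
\hat Z=A-\sum_{i=0}^n\alpha_i\sqrt{\hat\rho^2+(\zeta-\zeta_i)^2},
\]
where $A\to1$ and $\alpha_i\to\frac12$ as $\epsilon\to0$. Consider the Calderbank-Pedersen ASD Einstein metric with eigenfunction $\hat\rho^{-1/2}\hat Z$ \cite{CP}, on the domain $\hat Z>0$. It is conformally compact and regular, and its normalised rod vectors are the coefficient vectors $v_i$ of the linear pieces of $\hat Z(0,\zeta)$; see \cite{CS,ALR} and \cite[\S\S4.4, 5.1]{Ar}. These are local computations and do not use integrality. Its orbit space metric is
\[
h=\hat Z^{-2}\big(\hat Z_{\hat\rho}^2+\hat Z_\zeta^2-\hat Z\hat Z_{\hat\rho}/\hat\rho\big)(\d\hat\rho^2+\d\zeta^2),
\]
so $l_i=O(\sqrt\epsilon)$. The solution is symmetric. As $\epsilon\to0$ it converges smoothly near $\hat Z=0$ to the hyperbolic metric, so $\gamma\to\gamma_0$. For small $\epsilon$ it is the required zero. Thus
\begin{equation}\label{N}
\mathcal N\geq1
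\end{equation}
in both classes. This proves Theorem \ref{thm:conical}. \qed

\section{Gravitational instantons}\label{sec:GI}

\subsection{Prescribed conformal infinity}
We prove Theorem \ref{thm:dirichlet}. Any $T^2$-invariant conformal class on $\partial M$ contains an invariant metric. This takes the form of a boundary metric after an equivariant diffeomorphism which extends over $M$. If all $e_i\geq3$, the rod data are definite. If $e_i=e_{n+1-i}$, the linear map $u_0\mapsto u_{n+1}$, $u_1\mapsto u_n$ makes them symmetric. In both cases $|\det(u_a,u_b)|$ increases strictly with $b\geq a$, so the $u_i$ are pairwise independent.

Put $k^0_i=|e_i|-2\geq1$, and consider the solutions of
\begin{equation}\label{homotopy}
(1-s)\,l+s\,k=k^0,\qquad0\leq s\leq1 .
\end{equation}
From the definition of $k$, we have $\sum k_i\geq\sum_{i=1}^n\beta_i-2$. Hence $(1-s)\sum l_i+s\sum\beta_i\leq C$. Any sequence of solutions of \eqref{homotopy} therefore has a subsequence satisfying (A) or (C) in Proposition \ref{prop:compact}.

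Along this subsequence $G$ is bounded on the core. Since $\kappa_\pm\geq-3$, \eqref{k} gives $k_i\leq Cl_i$. Then \eqref{homotopy} bounds $l_i$ below. So the solution set of \eqref{homotopy} is compact, and $\deg(k-k^0)=\mathcal N\neq0$. The linear part of $\beta\mapsto k$ is strictly diagonally dominant, so $k=k^0$ means that all $\beta_i=1$. The corresponding metric is smooth. This proves Theorem \ref{thm:dirichlet}. \qed

\subsection{The Chen-Teo and Li-Sun manifolds}
We prove Theorem \ref{thm:CT}. Let $\gamma$ be the metric in \eqref{YT}, use the basis $(\partial_\phi,\partial_\tau)$ of $\R^2$, and put
\[
u_0=\partial_\phi,\qquad u_1=T\partial_\tau+\tfrac12\partial_\phi,\qquad u_2=T\partial_\tau-\tfrac12\partial_\phi .
\]
Continue with $u_{i+1}=-u_{i-1}$ for $2\leq i\leq n-1$, and $u_{n+1}=u_n-u_{n-1}=\pm u_0$. These are the rod data of $X_n$, with boundary $Y_T$. They are symmetric for $\sigma=(-1)^{n/2}{\rm diag}(1,-1)$. Only three directions occur, and any two independent $u_a,u_b$ have determinant $\pm T$. We work with symmetric solutions and let $T$ vary.

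The vectors $u_0,u_{n+1}$ and the metric $\gamma$ do not depend on $T$. So parts (i) and (ii) of Proposition \ref{prop:compact}, and Proposition \ref{prop:neck}, apply whenever $L=\sum l_i$ is bounded, even if $T\to0$ or $T\to\infty$. We will also use the volume density at a turning point:
\begin{equation}\label{density}
\lim_{r\to0}r^{-4}\Vol B(P_i,r)=\frac1{8\det(v_i,v_{i+1})}=\frac{\beta_i\beta_{i+1}}{8T}.
\end{equation}

Put $x=l/L$, $y=\log T$ and $\beta_{\max}=\max_{1\leq i\leq n}\beta_i$. For small $\eta>0$, let $\Pi$ be the nearest-point projection onto the compact convex set
\[
\mathcal C_\eta=\Big\{(x,y):\ x_i=x_{n+1-i}\geq\eta,\ \ \textstyle\sum x_i=1,\ \ |y|\leq|\log\eta|\Big\},
\]
and define
\[
\Theta=(x,y)-\Pi\big(x+\beta,\ y+1-\beta_{\max}\big).
\]
Deform the second term linearly to a constant in $\mathcal C_\eta$. All zeros stay over $\mathcal C_\eta$, so they form a compact set when $L$ lies in a compact subset of $(0,\infty)$. Hence $(L-L^0,\Theta)$ has degree $\pm\mathcal N\neq0$ for every $L^0>0$. By the definition of $\Pi$, a zero of $\Theta$ satisfies
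\begin{equation}\label{VI}
\beta_i=\beta_{\max}\ \text{ if }x_i>\eta,\qquad \beta_{\max}\leq1\ \text{ if }T>\eta,\qquad \beta_{\max}\geq1\ \text{ if }T<1/\eta .
\end{equation}

\begin{proposition}\label{prop:interior}
Let $0<L_1\leq L_2$. For small $\eta$, every zero of $\Theta$ with $L_1\leq L\leq L_2$ lies over the relative interior of $\mathcal C_\eta$, and therefore has all $\beta_i=1$.
\end{proposition}

\begin{proof}
Suppose there is a sequence of zeros over the boundary, with $\eta\to0$. At least one finite rod survives. There are three cases.

If $T\to\infty$, then $\beta_{\max}\leq1$. So $v_i=u_i/\beta_i$ is unbounded on every finite rod, which is impossible for a surviving one.

If $T\to0$, let $R_b$ be the first surviving finite rod. Then $\beta_b=\beta_{\max}\geq1$, and $u_b\to\pm\frac12u_0$. So the limit of $v_b$ is parallel to $v_0$. Proposition \ref{prop:neck} gives $\beta_b\to\frac12$, a contradiction.

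If $T\to T_\infty\in(0,\infty)$, then $\beta_{\max}=1$ and some $x_i=\eta$. So there are consecutive surviving rods $R_a,R_b$ with $b\geq a+2$ and $\beta_a=\beta_b=1$. Let $o$ be their meeting point in the limit. By \eqref{density} and Bishop-Gromov, the density at $o$ is at most $1/(8T_\infty)$. By Proposition \ref{prop:neck}, $u_a$ and $u_b$ are independent and the limit is regular at $o$. Their determinant is $\pm T_\infty$, so the density is exactly $1/(8T_\infty)$.

Consequently, the Bishop-Gromov ratios at $P_a,\dots,P_{b-1}$ are constant up to $o(1)$ over all radii tending to zero. Rescale so that the longest of $R_{a+1},\dots,R_{b-1}$ has length $1$. By Proposition \ref{prop:local}, the metrics converge smoothly near its midpoint to a Ricci-flat metric, after a linear change of $\theta$.

Let $r$ be the distance to either end of this rod, and let $V(R)$ be the volume of $\{r\leq R\}$. Then
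\[
\int_{r\leq R}\big(4-\tfrac12\Delta_gr^2\big)\rho\,\d A=4V-RV'=-R^5(V/R^4)' .
\]
The integrand is at least $-o(1)$, by Laplacian comparison, and $V/R^4$ is constant up to a factor $1+o(1)$. So $\frac12\Delta_gr^2=4$ in the limit near the midpoint. Bochner's formula then gives $\frac12\nabla^2r^2=g$. Evaluating on a Killing field along the rod, we get $r\,\partial_r\log N=1$. This holds for the distances to both ends, so $N$ increases in both directions along the rod. This is a contradiction.
\end{proof}

Since the degree is non-zero, there is a smooth solution with any prescribed $L>0$. It remains to prescribe $T$.

Let $T_n$ be the infimum of $T$ over smooth symmetric solutions with $L=1$. The second case in the proof above shows that $T_n>0$. On the other hand, $T\to0$ along any sequence of smooth symmetric solutions with $L\to0$. Otherwise the parallel rods $R_0,R_{n+1}$ would meet in the limit at a point of finite density, by \eqref{density}, contrary to Proposition \ref{prop:neck}.

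Given $0<T_*<T_n$, choose $L_1<1$ such that all smooth symmetric solutions with $L=L_1$ have $T<T_*$. Apply Proposition \ref{prop:interior} on $[L_1,1]$. If no zero of $\Theta$ in this range had $T=T_*$, the degree of $(L-L^0,\Theta)$ on $\{T>T_*\}$ would be independent of $L^0\in[L_1,1]$. But it is $0$ at $L^0=L_1$ and $\pm\mathcal N$ at $L^0=1$. So there is a smooth solution with $T=T_*$. This proves Theorem \ref{thm:CT}. \qed

\section{Final remarks}\label{sec:final}

The metrics obtained here are not explicit, and we do not claim that they are unique or Hermitian. We have shown that $\mathcal N\geq1$, but not that $\mathcal N=1$.

We have not treated data which are neither definite nor symmetric. A path from such data to \eqref{base} passes through a configuration in which $u_0$ and $u_{n+1}$ are parallel. There the finite rods might escape together towards one end of the axis, and symmetry was used in Step 2 of \S\ref{sec:compact} to exclude this. An estimate replacing that step would be the main ingredient in extending Theorem \ref{thm:conical} to all rod structures, and Theorem \ref{thm:CT} to odd $n$ and to rotation angles other than $\pi$.

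\end{document}
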